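\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ma}{\mathscr{M}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\st}{\mathsf{t}}
\DeclareMathOperator{\dv}{div}
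\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}}

\begin{document}

\title[Steady Prandtl Expansion at Arbitrary Mach Number]
{The Steady Prandtl Expansion for Navier--Stokes--Fourier Flows
at Arbitrary Mach Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a steady, viscous, heat-conducting ideal gas above a no-slip plate
which is either insulated or kept at a prescribed temperature. Guo and Wang
justified the Prandtl expansion in this setting for a small Mach number and a
short plate. We remove both restrictions. The outer shear flow may be subsonic,
supersonic or of mixed type, provided that it is not sonic at infinity. The
plate may have any finite length on which the Prandtl layer is smooth and
attached. We write the equations in streamline coordinates and solve the
linearized problem under a weighted antiperiodic condition in the streamwise
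variable. The energy flux of this problem is indefinite wherever the flow is
subsonic. The main point is that its integral is nevertheless positive at every
Mach number, up to errors that vanish with the viscosity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The coupling between the velocity layer and the thermal layer is strongest in a
fast gas, where friction heats the fluid near the wall by an amount comparable
to its temperature. The purpose of this paper is to justify boundary layer
theory for such flows. In $\Omega=(0,L)\times\R_+$, with coordinates $(x,Y)$, we
study the steady Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\begin{cases}
\dv(\rho\bU)=0,\qquad P=\rho T,\\
\rho(\bU\cdot\nabla)\bU+\nabla P=\eps(\mu\Delta\bU+\lambda\nabla\dv\bU),\\
c_v\rho\,\bU\cdot\nabla T+P\dv\bU=\eps\big(\kappa\Delta T+\Phi(\nabla\bU)\big).
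\end{cases}
\end{equation}
Here $\bU=(U,V)$ and
$\Phi=\frac\mu2|\nabla\bU+\nabla\bU^t|^2+(\lambda-\mu)(\dv\bU)^2$. The constants
$\mu,\kappa,c_v>0$ and $\lambda\ge0$ are arbitrary, and $c_p:=c_v+1$. On the wall
$Y=0$ we require
\begin{equation}\label{BC}
\bU=0,\qquad\text{and either}\quad \pa_YT=0\ \ \text{(NT)}\quad\text{or}\quad
T=T_b(x)>0\ \ \text{(DT)}.
\end{equation}
A function is called \emph{rapidly decreasing} if it is smooth up to the boundary
and it decays, together with each derivative, faster than every power of the
normal variable, uniformly in $x$.

\step{The outer flow:}
We fix a shear solution $(\rho_E,u_E,0,T_E)(Y)$ of the Euler equations with
\begin{equation}\label{H1}
\rho_ET_E=1,\qquad \inf u_E>0,\quad \inf T_E>0,\qquad
u_E',\,T_E'\ \text{rapidly decreasing}.
\end{equation}
Its Mach number is $\Ma(Y):=u_E\sqrt{c_v/(c_pT_E)}$.

\step{The velocity and thermal layers:}
In the variable $y=Y/\sqrt\eps$, the layer solves
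\begin{equation}\label{Pr}
\begin{cases}
(\bar\rho_p\bar u_p)_x+(\bar\rho_p\bar v_p)_y=0,\qquad \bar\rho_p\bar T_p=1,\\
\bar\rho_p(\bar u_p\pa_x+\bar v_p\pa_y)\bar u_p=\mu\pa_y^2\bar u_p,\\
c_p\bar\rho_p(\bar u_p\pa_x+\bar v_p\pa_y)\bar T_p
=\kappa\pa_y^2\bar T_p+\mu(\pa_y\bar u_p)^2,
\end{cases}
\end{equation}
with the conditions \eqref{BC} at $y=0$. We write
\[
(\rho_p,u_p,T_p):=(\bar\rho_p,\bar u_p,\bar T_p)-(\rho_E,u_E,T_E)(0),\qquad
v_p:=\bar v_p-\bar v_p(x,\infty).
\]
By an \emph{attached layer} we mean a smooth solution on $[0,L]\times[0,\infty)$
such that
\begin{equation}\label{H2}
\bar T_p>0,\quad \bar u_p>0\ \text{for }y>0,\quad \pa_y\bar u_p(x,0)>0,\quad
u_p,\,T_p\ \text{rapidly decreasing}.
\end{equation}

Guo--Wang \cite[Theorem 1.1]{GW} constructed solutions of
\eqref{NSF}--\eqref{BC} which equal the outer flow plus the layer up to
$O(\sqrt\eps)$, under the restriction $\eps\ll L\ll\sup\Ma\ll1$. We prove the same
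expansion with no smallness of $\Ma$ or $L$.

\subsection{Main ideas and main theorem}
Even under a supersonic stream the gas is subsonic next to the wall. The inviscid
part of the remainder equations therefore changes type inside the layer, and
disturbances can travel upstream \cite{Lig}. One can neither solve an elliptic
equation for the pressure, as in \cite{GW}, nor march in $x$. Our argument has
five ingredients.

\step{$\bullet$ Streamline coordinates.}
We take the height of the streamlines as an unknown, in a von Mises
transformation regularized at the wall. The continuity equation then holds
identically, and the nonlinear problem can be solved by a contraction with no
loss of derivatives.

\step{$\bullet$ A weighted antiperiodic condition.}
We extend the approximate solution periodically beyond $[0,L]$, with period
$\ell$. We invert the linearized operator on functions with
$f(x+\ell)=-e^{\gamma\ell}f(x)$, and we allow a force outside $[0,L]$. A large
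$\gamma$ replaces the smallness of $L$. The minus sign makes all the exponents
$\gamma+ik$ nonreal, so that the linearized Euler equations are invertible
whatever their type.

\step{$\bullet$ The energy flux.}
Let $Ua$, $Ub$, $T\theta$ and $p$ be the perturbations of $U$, $V$, $T$ and $P$ on
a fixed streamline. We test the momentum equations with the quotients $(a,b)$,
in the spirit of \cite{GI,GZ}. A multiple of the total enthalpy is subtracted to
make the temperature multiplier regular at the wall, for NT and DT alike. Away
from the wall, the resulting flux is essentially
\[
\frac{B^2}{\rho U^2}+\frac{S^2}{c_pP}+\rho U^2b^2+\frac{\Ma^2-1}{\rho U^2}\,p^2,
\qquad B=\rho U^2a+p,\quad S=c_pP\theta-p,
\]
where $\Ma$ now stands for the local Mach number.

\step{$\bullet$ The sign of the pressure term.}
At high frequencies in $x$, the quantities $B$ and $S$ decouple from $p$, and a
virial identity shows that the last two terms of the flux have nearly the same
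integral. At bounded frequencies, $p$ is small because the layer is thin and the
linearized Euler equations are invertible.

\step{$\bullet$ The pressure inside the layer.}
All errors due to the $x$-dependence of the profile carry a weight whose integral
in the normal direction is $O(\sqrt\eps)$. With such a weight, the normal momentum
equation bounds $p^2$ by the product of $\|Ub\|$ and $\sqrt\eps\|\nabla p\|$. This
requires no information on the sonic set.

\begin{theorem}[Main Theorem]\label{main}
Let $L>0$ be arbitrary. Assume \eqref{H1} and $\Ma(\infty)\neq1$, and let an attached
layer on $[0,L]$ be given, for NT or for DT. There are $\eps_0,C>0$ and a rapidly
decreasing Euler corrector $v_E^1(x,Y)$, independent of $\eps$, with the following
property. For $0<\eps\le\eps_0$, the problem \eqref{NSF}--\eqref{BC} has a strong
solution with $\rho^\eps\in C\cap H^1_{loc}(\overline\Omega)$ and
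$U^\eps,V^\eps,T^\eps\in C^1\cap H^2_{loc}(\overline\Omega)$ such that
\begin{equation}\label{exp}
\Big\|\Big(\rho^\eps-\rho_E-\rho_p,\ U^\eps-u_E-u_p,\
\frac{V^\eps}{\sqrt\eps}-v_E^1-v_p,\ T^\eps-T_E-T_p\Big)\Big\|_{L^\infty(\Omega)}
\le C\sqrt\eps .
\end{equation}
The skin friction and the heat flux satisfy
\begin{equation}\label{flux}
\sup_{0\le x\le L}\big|\sqrt\eps\,\pa_Y(U^\eps,T^\eps)(x,0)
-\pa_y(\bar u_p,\bar T_p)(x,0)\big|\le C\sqrt\eps .
\end{equation}
\end{theorem}

\begin{remark}
Attached layers exist for every Mach number and every $L$: the self-similar ones
are constructed in Appendix \ref{app}. Layers with general inflow data are
constructed for small $L$ in \cite{GW2}. We assume no monotonicity or concavity.
Only finitely many derivatives and a finite rate of decay enter the proof, and we
work with smooth data to avoid counting them.
\end{remark}

\begin{remark}
If $\Ma(\infty)=1$, one may change $u_E$ for $Y\ge Y_0$ and apply the theorem. Hence,
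on $(0,L)\times(0,Y_0)$ with any fixed $Y_0$, the conclusion holds with no condition
on the Mach number. This includes the uniform sonic stream.
\end{remark}

\begin{remark}
The sides $x=0,L$ are artificial boundaries, and \cite{GW} designs conditions
there which suit its estimates. We do not impose those conditions, and we make no
claim about that particular boundary value problem at large Mach number. Instead,
Theorem \ref{thmN} gives the expansion to every order. It also shows that, among
nearby solutions, ours is determined by its values in two thin strips along the
sides and depends stably on them.
\end{remark}

\subsection{Related work}\leavevmode

\step{$\bullet$ Steady incompressible flows:}
The von Mises transformation underlies Oleinik's theory of the Prandtl equations
\cite{OS}. The expansion was justified by Guo--Nguyen \cite{GN} over a moving plate,
by G\'erard-Varet--Maekawa \cite{GM} for forced periodic shear flows, and by
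Guo--Iyer \cite{GI} over a short plate at rest. Gao--Zhang \cite{GZ} treated plates
of any length for monotone concave layers, and Iyer--Masmoudi \cite{IM} treated the
half-line near the Blasius profile. Recent extensions concern axisymmetric flows
\cite{GLMZ} and strong suction \cite{MW}. The positivity of the viscous term
against a quotient multiplier, and its use together with a Hardy-type inequality,
come from \cite{GI,GZ,IM}.

\step{$\bullet$ Steady compressible flows:}
The closest work is \cite{GW}. To leading order, our $S$ and our streamline
displacement $\eta$ are multiples of its pseudo entropy and its quotient. The
companion paper \cite{GW2} builds approximate solutions for uniformly subsonic
outer flows and small $L$. Li--Yang--Zhang \cite{LYZ} proved the stability of forced
isentropic shear layers with a short period for all Mach numbers below one. The
bibliography of \cite{MW} lists a work entitled \emph{Steady Prandtl Expansion for
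Subsonic Flows}, which we have not seen. We therefore claim no priority for
subsonic flow over a short plate. An inviscid limit for supersonic isentropic shear
flows, due to Jiang and Zhou, is reported in \cite[Section 1.3]{GW}. We know of no
earlier justification of the layer \eqref{Pr} for supersonic or transonic flow.

\step{$\bullet$ Other tools:}
Lemma \ref{lemR} follows the scheme of Matsumura--Nishida \cite{MN}. Making a
developing layer periodic by forcing it in a buffer zone is the idea of the fringe
method in numerical simulation \cite{NNH}.

\step{Organization of the paper:}
Section \ref{sec2} introduces the coordinates, spaces and norms. Section \ref{sec3}
proves the uniform estimate for the linearized system, and Section \ref{sec4} solves
that system. The approximate solution is built in Section \ref{sec5}, and Theorem
\ref{main} is proved in Section \ref{sec6}.

\section{Preliminary: Coordinates, Function Spaces and Norms}\label{sec2}

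\subsection{Streamline coordinates}
Put $h:=\sqrt\eps$. Fix a smooth function $m$ with $m(z)=z$ on $[0,1]$, $m>0$ on
$(0,\infty)$, and $m=1$ on $[2,\infty)$. Streamlines are labelled by $\zeta\ge0$. We
write $z=\zeta/h$, and $m$ is always evaluated at $z$.

Let $A,T,\cY$ be functions of $(x,\zeta)$ such that $\cY(x,0)=0$ and $A$, $T$,
$J:=\cY_\zeta$ are bounded below by a positive constant. At the point
$(x,Y)=(x,\cY(x,\zeta))$ we define
\begin{equation}\label{fields}
\rho=\frac1{AJ},\qquad P=\rho T,\qquad \bU=(U_1,U_2)=(U,V)=mA\,(1,\cY_x).
\end{equation}
From now on $\pa_x$ and the subscript $x$ denote differentiation at fixed $\zeta$. The
physical derivatives are
\[
\pa_1=\pa_x-\cY_x\pa_2,\qquad \pa_2=J^{-1}\pa_\zeta,
\]
and $\nabla,\dv,\Delta$ refer to them. For $\psi=\int_0^\zeta m\,d\zeta'$ we have
$\rho\bU=(\pa_2\psi,-\pa_1\psi)$. Thus the continuity equation and the no-slip
condition hold identically. Also $\bU\cdot\nabla=U\pa_x$ and $\dv\bU=-U\rho_x/\rho$. So
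\eqref{NSF} reduces to $\cR(A,T,\cY)=0$, where
\begin{equation}\label{res}
\begin{split}
\cR_j&=\rho U\pa_xU_j+\pa_jP-h^2(\mu\Delta U_j+\lambda\pa_j\dv\bU),\qquad j=1,2,\\
\cR_3&=c_p\rho UT_x-UP_x-h^2\big(\kappa\Delta T+\Phi(\nabla\bU)\big).
\end{split}
\end{equation}

\subsection{Admissible profiles}
Let $\ell:=L+2$ and
\[
\omega(\zeta):=(1+z)^{-2}+h(1+\zeta)^{-2},\qquad\text{so that}\quad
\int_0^\infty\omega\,d\zeta=2h .
\]
For functions depending on $h$, we write $f\in\cO$ if
$|\pa_x^i(h\pa_\zeta)^jf|\le C_{ij}\,\omega$ for all $i,j\ge0$. We write $f\in\cB$ if $f$ is
uniformly bounded and $f_x,hf_\zeta\in\cO$. The symbol $\cO W$ stands for a linear
combination of the components of $W$ with coefficients in $\cO$.

An \emph{outer state} is a pair $(A_e,T_e)(\zeta)$ with positive infima and rapidly
decreasing derivatives such that, with $J_e:=T_e/A_e$,
\begin{equation}\label{alpha}
\alpha:=\frac{T_e^2}{A_e^3}\Big(1-\frac{c_vA_e^2}{c_pT_e}\Big)
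\quad\text{satisfies}\quad \alpha(\infty)\ne0 .
\end{equation}
The bracket is $1-\Ma^2$. Its sign and its zeros will play no role.

\begin{definition}\label{adm}
A family $(A,T,\cY)$ of smooth functions, indexed by small $h$ and $\ell$-periodic in
$x$, is an \emph{admissible profile} if $A,T,J\ge c>0$, if $\cY|_{\zeta=0}=0$, if
$T_\zeta|_{\zeta=0}=0$ in the case NT, and if for some outer state
\[
A-A_e,\quad T-T_e,\quad J-J_e,\quad \cY_x,\quad P_\zeta\ \in\cO .
\]
\end{definition}

A profile is not required to solve any equation. Integrating $P_\zeta$ and $\pa_x^iJ$
in $\zeta$, we find
\begin{equation}\label{prof}
|P-1|\lesssim h,\qquad |\pa_x^i\cY|\lesssim hm\ \ (i\ge1),\qquad U\simeq m,\qquad
|\pa_1U|+|\pa_2V|\lesssim m\omega .
\end{equation}
The functions $m,\rho,U,V,T,P,J$ belong to $\cB$, and $\nabla P\in\cO$. If $f\in\cB$, then
$\pa_1f$ and $h^j\nabla^jf$, $j\ge1$, belong to $\cO$. Finally,
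$|\nabla f|\simeq|(f_x,f_\zeta)|$ for every $f$.

\subsection{Function spaces}
Let $\gamma\ge1$. We call $f$ a \emph{Floquet function} if
$f(x+\ell,\zeta)=-e^{\gamma\ell}f(x,\zeta)$. Then
\[
f=\sum_k f_k(\zeta)e^{\tau x},\qquad \tau=\gamma+ik,\qquad
k\in\tfrac\pi\ell(2\mathbb Z+1).
\]
We use
\[
(f,g):=\int_0^\ell\!\!\int_0^\infty f\bar g\,e^{-2\gamma x}d\zeta dx,\qquad
\|f\|^2:=(f,f),\qquad \|f\|_\omega:=\|\sqrt\omega f\|,
\]
and $L^2$, $H^j$ denote the corresponding spaces of Floquet functions. We also write
$\la Q\ra:=\int_0^\ell\int_0^\infty Qe^{-2\gamma x}Jd\zeta dx$ and
$\la f,g\ra:=\la f\bar g\ra$, which use the physical measure $dY=Jd\zeta$. The adjoint of
$\pa_x$ for $(\cdot,\cdot)$ is $\pa_x^*=2\gamma-\pa_x$. It acts on the mode $k$ as
multiplication by $\bar\tau$, so
\begin{equation}\label{adj}
\gamma\|f\|\le\|f_x\|=\|\pa_x^*f\| .
\end{equation}
The same holds for $\pa_1$ and $\la\cdot,\cdot\ra$, by Fourier series at fixed $Y$.

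Let $\bX$ be the space of Floquet triples $\Xi=(a,\theta,\eta)$ with
\[
\|\Xi\|_{\bX}:=\|a\|_{H^1}+\|(ma,\theta,\eta,m\eta_x)\|_{H^2}<\infty
\]
and with the wall conditions
\begin{equation}\label{wall}
\eta=0,\qquad \theta_\zeta=0\ \text{(NT)}\quad\text{or}\quad\theta=0\ \text{(DT)}
\qquad\text{at }\zeta=0 .
\end{equation}
Hardy's inequality gives $\|f/m\|_{H^1}\le C_h\|f\|_{H^2}$ when $f|_{\zeta=0}=0$. Hence
finite Fourier sums with coefficients in $C_c^\infty([0,\infty))$ satisfying
\eqref{wall} are dense in $\bX$.

\subsection{The linearized operator}
Fix an admissible profile. Let $\cL$ be the derivative at $\Xi=0$ of the map
$\Xi\mapsto\cR(A(1+a),T(1+\theta),\cY+\eta)$. Set
\begin{equation}\label{unk}
\begin{gathered}
w=\eta_x,\qquad b=w+\cY_xa,\qquad r=-a-\pa_2\eta,\qquad p=P(r+\theta),\\
\xi=(\xi_1,\xi_2)=(a,b),\qquad W=(a,b,\theta,p).
\end{gathered}
\end{equation}
Then $|w|+|r|+|\nabla\eta|\lesssim|W|$. The first variations of $\bU,\rho,P$ are
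$U\xi,\rho r,p$. If a function $f$ has variation $\dot f$, then $\nabla f$ has variation
$\nabla\dot f-\pa_2f\,\nabla\eta$. So the variations of $\nabla U_j$, $\nabla T$ and $\dv\bU$
are
\[
G_j=\nabla(U\xi_j)-\pa_2U_j\nabla\eta,\qquad G_3=\nabla(T\theta)-\pa_2T\,\nabla\eta,\qquad
d=G_1\cdot e_1+G_2\cdot e_2 .
\]
We apply the same rule once more. Since $\nabla P$, $\pa_x(\bU,T)$, $h\nabla\bU$ and
$h^2\nabla^2(\bU,T)$ belong to $\cO$, we get
\begin{equation}\label{L}
\begin{split}
\cL_j\Xi&=\rho U^2\pa_x\xi_j+\pa_jp-h^2(\mu\dv G_j+\lambda\pa_jd)+\cO W,\qquad j=1,2,\\
\cL_3\Xi&=U(c_pP\theta_x-p_x)-h^2\kappa\dv G_3+\cO W+h\cO(G_1,G_2).
\end{split}
\end{equation}
The operator $\cL$ is bounded from $\bX$ to $L^2$. From \eqref{prof} and
$b-\pa_1\eta=-\cY_xr$ we obtain
\begin{equation}\label{G}
\begin{aligned}
G_1&=U\nabla a+\pa_2U\,(ae_2-\nabla\eta)+O(m\omega|W|),&
G_3&=T\nabla\theta+h^{-1}\cO W,\\
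G_2&=U\nabla b+\pa_2U\,be_2+O(m\omega|W|),&
d&=U\dv\xi+O(m\omega|W|).
\end{aligned}
\end{equation}
Varying the identity $\dv\bU=-U\rho_x/\rho$ gives a second formula,
\begin{equation}\label{d}
d=-\bU\cdot\nabla r+a\dv\bU .
\end{equation}
The Bernoulli and entropy variables are
\[
B:=\rho U^2a+p,\qquad S:=c_pP\theta-p .
\]
In $\eta_\zeta=-J(a+r)$ and in $B,S$, replace the coefficients by their outer values
and eliminate $a,\theta$. This gives
\begin{equation}\label{eta}
\eta_\zeta=\alpha p-\frac{T_e^2}{A_e^3}B+\frac{J_e}{c_p}S+\cO W .
\end{equation}

\subsection{Norms and two useful estimates}
We define
\begin{equation}\label{norms}
\begin{gathered}
D:=h\|\sqrt m\,\nabla\xi\|+h\|\nabla\theta\|,\qquad Z:=\|m(B,S,b)\|,\\
N_0:=D+Z+\|W\|_\omega,\qquad N:=N_0+h\|\nabla p\| .
\end{gathered}
\end{equation}
Until $\gamma$ is fixed in Section \ref{ss35}, we assume that $h$ is small and
$\gamma h\le1$. Constants $C,c$ without subscripts, and those implied by $\lesssim$, are
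\emph{independent of $h$ and $\gamma$}. All constants depend on the profile only through
the bounds in \eqref{alpha} and Definition \ref{adm}, including those for the outer
state.

For $z\le2$ we have $\omega\gtrsim1$. For $z\ge2$ we have $m=1$ and
$|a|+|\theta|\lesssim|(B,S,p)|$. Together with \eqref{adj} and \eqref{G}, this gives
\begin{equation}\label{easy}
\|(B,S,b,w,\eta)\|+h\|G\|\lesssim N_0,\qquad \|W\|\lesssim N+\|p\|\lesssim h^{-1}N,
\end{equation}
where $G=(G_1,G_2,G_3)$.

\begin{lemma}\label{lemH}
For $0<z_0\le1$, we have $\|W\mathbf 1_{\{z\le z_0\}}\|^2\lesssim z_0^{1/2}N^2$.
\end{lemma}

\begin{proof}
For $z,z'\in(0,1)$, the Cauchy--Schwarz inequality gives
$|f(z)-f(z')|^2\le|\log(z/z')|\int_0^1t|f'(t)|^2dt$. Average over $z'\in(\frac12,1)$ and
integrate over $z\in(0,z_0)$. Apply the result to $W$, with $\pa_z=h\pa_\zeta$, and
integrate in $x$.
\end{proof}

The next lemma concerns one mode of the linearized Euler equations. It is the only
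place where $\Ma(\infty)\neq1$ is used. Its norms are taken on $\R_+$.

\begin{lemma}\label{lemE}
Let $\tau=\gamma+ik$ with $\gamma\ge1$ and $|k|\ge\pi/\ell$. For $f=(f_1,f_2)\in L^2(\R_+)$, the
problem
\begin{equation}\label{ode}
p'+\tau^2A_e\eta=f_1,\qquad \eta'-\alpha p=f_2,\qquad \eta(0)=0
\end{equation}
has a unique solution in $H^1(\R_+)$, and $\|(p,\eta)\|_{H^1}\lesssim|\tau|^6\|f\|_{L^2}$. If
$f$ is rapidly decreasing, so is $(p,\eta)$, with bounds polynomial in $|\tau|$.
\end{lemma}

\begin{proof}
Since $\int(p\bar\eta)'=0$, we have
\[
\int\alpha|p|^2-\tau^2\int A_e|\eta|^2=-\int(f_1\bar\eta+p\bar f_2).
\]
Let $R=\|f\|\,\|(p,\eta)\|$. As $\operatorname{Im}\tau^2=2\gamma k$, the imaginary part gives
$\|\eta\|^2\lesssim R$. Hence $|\int\alpha|p|^2|\lesssim|\tau|^2R$ and
$\|p'\|^2\lesssim|\tau|^4R+\|f\|^2$. Moreover,
\[
|\alpha(\infty)|\,\|p\|^2\le\Big|\int\alpha|p|^2\Big|
+2\|\alpha-\alpha(\infty)\|_{L^1}\|p\|\,\|p'\| .
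\]
It follows that $\|(p,\eta)\|\lesssim|\tau|^4\|f\|$, and \eqref{ode} gives the $H^1$ bound.

The operator $(p,\eta)\mapsto(\alpha p-\eta',\,p'+\tau^2A_e\eta)$ on $H^1\times H^1_0$ is a
bounded perturbation of a self-adjoint one. Its adjoint is obtained by replacing
$\tau$ with $\bar\tau$. Both are bounded below, so both are invertible. For the decay,
apply the estimate to $\min(1+\zeta,R')^j(p,\eta)$, use induction on $j$, and let
$R'\to\infty$. Higher derivatives are read off from \eqref{ode}.
\end{proof}

\section{Uniform Estimate for the Linearized System}\label{sec3}

\begin{theorem}\label{thmU}
For every admissible profile there are $\gamma\ge1$ and $h_0,C>0$ such that
\[
N\le Ch^{-1}\|\cL\Xi\|\qquad\text{for all }\Xi\in\bX\text{ and }0<h\le h_0 .
\]
\end{theorem}

By density we may assume in this section that $\Xi$ is real, smooth, and zero for
large $\zeta$. We write $F=\cL\Xi$.

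\subsection{The pressure inside the layer}
For a test function we set $[\varphi]:=h\|(\varphi_x,\varphi_\zeta)\|+\|\varphi\|_\omega$. Note
that $[g\varphi]\le C_g[\varphi]$ for $g\in\cB$.

\begin{lemma}\label{lemW}
If $\varphi\in H^1$ vanishes at $\zeta=0$, then
\begin{equation}\label{weak}
|(B_x,\varphi)|+|((US)_x,\varphi)|+|(p_\zeta+(mUb)_x,\varphi)|
\lesssim N[\varphi]+\|F\|\,\|\varphi\| .
\end{equation}
\end{lemma}

\begin{proof}
Up to terms $\cO W$, the inviscid parts of $(\cL_1+\cY_x\cL_2)\Xi$, $\cL_3\Xi$ and
$J\cL_2\Xi$ are
\[
B_x+\rho U^2\cY_xb_x,\qquad (US)_x,\qquad p_\zeta+(mUb)_x .
\]
We integrate the viscous terms by parts once. By \eqref{adj} and \eqref{easy}, they
contribute $O(h\|G\|[\varphi])=O(N[\varphi])$. The terms $\cO W$ and $h\cO G$ contribute
$O(N\|\varphi\|_\omega)$. Finally, $|\cY_x|\lesssim h$ gives
$|(\rho U^2\cY_xb_x,\varphi)|\le\|b\|\,\|(\rho U^2\cY_x\varphi)_x\|\lesssim N[\varphi]$.
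\end{proof}

\begin{lemma}\label{lemP}
For each $\nu>0$ there is $C_\nu$, independent of $\gamma$, such that for small $h$
\[
\|W\|_\omega\le\nu N+C_\nu(Z+\|F\|).
\]
\end{lemma}

\begin{proof}
Let $\varpi(\zeta)=\int_0^\zeta\omega\le2h$ and $\varphi=\varpi p$. Then $\varphi$ vanishes at the
wall, $[\varphi]\lesssim hN$, and $\|\varphi\|\le\|\varphi_x\|\lesssim N$. By \eqref{weak} and
\eqref{adj},
\[
\|p\|_\omega^2=-2(p_\zeta,\varphi)\lesssim\|mUb\|\,\|\varphi_x\|+hN^2+\|F\|N
\lesssim(Z+hN+\|F\|)N .
\]
For $z\ge z_0$ we have $|W|\le C_{z_0}(m|(B,S,b)|+|p|)$. So Lemma \ref{lemH} yields
\[
\|W\|_\omega^2\le Cz_0^{1/2}N^2+C_{z_0}\big(Z^2+(Z+hN+\|F\|)N\big).
\]
Choose $z_0$ small, apply Young's inequality, and then take $h$ small.
\end{proof}

\subsection{The gradient of the pressure}
Let $\bu=(u_1,u_2):=U\xi-\eta\,\pa_2\bU$. This is the perturbation of the velocity at a
fixed point of space. It vanishes at the wall, and
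\begin{equation}\label{Gu}
G_j=\nabla u_j+\eta\nabla\pa_2U_j,\qquad j=1,2 .
\end{equation}

\begin{lemma}\label{lemR}
We have $\|\nabla r\|+h^2\|\nabla^2\bu\|\lesssim h^{-1}N_0+\|F\|$. In particular,
$N\lesssim N_0+\|F\|$.
\end{lemma}

\begin{proof}
Put $\Lambda:=\|F\|+h^{-1}N_0+h\|\nabla r\|$. We have
$\nabla p=\nabla r+(P-1)\nabla r+P\nabla\theta+\cO W$. The terms $\eta\nabla\pa_2U_j$ in
\eqref{Gu} contribute $\cO W+h^{-1}\cO\eta$ to \eqref{L}. Hence \eqref{prof}, \eqref{d} and
\eqref{easy} give
\begin{equation}\label{St}
\nabla r-h^2(\mu\Delta\bu+\lambda\nabla\dv\bu)=\mathbf g,\qquad
\dv\bu=-\bU\cdot\nabla r+g_0,\qquad \|\mathbf g\|\lesssim\Lambda,
\end{equation}
where $g_0=a\dv\bU-\eta\,\pa_2\dv\bU$. Since $\dv\bU\in m\cO$ and
$h\pa_1\pa_2\bU\in\cO$,
\begin{equation}\label{g0}
\|\nabla g_0\|\lesssim h^{-2}N_0,\qquad \|\pa_1\bu\|\lesssim h^{-1}N_0 .
\end{equation}
We shall use
\begin{equation}\label{tr}
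\la\bU\cdot\nabla f,f\ra=\gamma\la Uf^2\ra-\tfrac12\la f^2\dv\bU\ra\ge-C\|f\|^2 .
\end{equation}

\step{Step 1. Tangential derivatives.}
Apply $\pa_1$ to the first equation in \eqref{St} and pair it with $h^2\pa_1\bu$. By
\eqref{tr} and the boundedness of $\pa_1\bU$,
\begin{align*}
\la\nabla\pa_1r,\pa_1\bu\ra&=-\la\pa_1r,\pa_1\dv\bu\ra+2\gamma\la\pa_1r,\pa_1u_1\ra\\
&\ge-C\|\nabla r\|\big(\|\nabla r\|+\|\nabla g_0\|+\gamma\|\pa_1\bu\|\big).
\end{align*}
The viscous terms give at least $ch^4\|\nabla\pa_1\bu\|^2-C\gamma^2h^4\|\pa_1\bu\|^2$. Also
$|\la\pa_1\mathbf g,\pa_1\bu\ra|\lesssim\Lambda\|\pa_1^2\bu\|$. With \eqref{g0} and
$\gamma h\le1$, we conclude that $h^2\|\nabla\pa_1\bu\|\lesssim\Lambda$.

\step{Step 2. The normal derivative of $r$.}
Since $\pa_2^2u_2=\pa_2\dv\bu-\pa_1\pa_2u_1$, the second momentum equation and Step 1 give
\[
\|\pa_2r-h^2(\mu+\lambda)\pa_2\dv\bu\|\lesssim\Lambda .
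\]
By the second equation in \eqref{St},
$h^2\|\pa_2\dv\bu+\bU\cdot\nabla\pa_2r\|\lesssim h\|\nabla r\|+N_0\lesssim\Lambda$. Pairing with
$\pa_2r$ and using \eqref{tr}, we get $\|\pa_2r\|\lesssim\Lambda$. It follows that
$h^2\|\nabla\dv\bu\|+h^2\|\pa_2^2u_2\|\lesssim\Lambda$.

\step{Step 3. The remaining derivatives.}
Let $f=h^2\mu\pa_2u_1$. The first momentum equation and Steps 1 and 2 show that
$\|\pa_1r-\pa_2f\|+\|\pa_1f\|+\|\pa_2r\|\lesssim\Lambda$. Expand in Fourier series at fixed $Y$
and integrate by parts in $Y$. Using $|g(0)|^2\le2\|g\|\,\|g'\|$ for each mode, we obtain
\[
|\la\pa_2f,\pa_1r\ra|\lesssim\|\pa_1f\|\,\|\pa_2r\|
+\big(\|\pa_1f\|\,\|\pa_2f\|\,\|\pa_1r\|\,\|\pa_2r\|\big)^{1/2}
\lesssim\Lambda(\Lambda+\|\pa_1r\|).
\]
Thus $\|\pa_1r\|^2\lesssim\Lambda(\Lambda+\|\pa_1r\|)$, so that $\|\pa_1r\|+\|\pa_2f\|\lesssim\Lambda$.

Altogether $\|\nabla r\|+h^2\|\nabla^2\bu\|\lesssim\Lambda$. For small $h$, the term
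$h\|\nabla r\|$ in $\Lambda$ is absorbed.
\end{proof}

\subsection{The energy estimate}
For a small constant $\delta>0$, let
\[
\chi:=\frac{\delta}{U+\delta},\qquad
\Theta:=\frac{B+S}{c_pP}=\theta+\frac{U^2}{c_pT}\,a .
\]
Up to a factor, $\Theta$ is the variation of the total enthalpy $c_pT+U^2/2$. It does
not contain $p$. The energy flux is
\begin{equation}\label{Q}
Q:=\rho U^2(a^2+b^2)+c_pP\theta^2+2(a-\theta)p+\frac{p^2}P-\chi c_pP\Theta^2 .
\end{equation}
We fix $\delta$, independently of $h$ and $\gamma$, so small that \eqref{coer} and
\eqref{Q2} below hold.

\begin{lemma}\label{lemEn}
We have
$\gamma\la Q\ra+cD^2\le C\big(\|W\|_\omega+Z+\gamma h\|W\|+h^{-1}\|F\|\big)N$.
\end{lemma}

\begin{proof}
Using $\la\cdot,\cdot\ra$, we pair the three equations \eqref{L} with
\[
\varphi_1=a-\chi\Theta,\qquad \varphi_2=b-\cY_x\chi\Theta=w+\cY_x\varphi_1,\qquad
\varphi_3=\frac{\theta-\chi\Theta}U=\frac\theta{U+\delta}-\frac{\chi U}{c_pT}\,a .
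\]
The coefficients of these multipliers lie in $\cB$. The force contributes
$O(\|F\|\,\|W\|)=O(h^{-1}\|F\|N)$. The terms $\cO W$ and $h\cO G$ contribute
$O(\|W\|_\omega N)$.

\step{Step 1. Inviscid terms.}
Since $\pa_1+\cY_x\pa_2=\pa_x$, their sum is the integral of
\[
\rho U^2(aa_x+bb_x)+c_pP\theta\theta_x+(a-\theta)p_x+w\pa_2p
-\chi\Theta(\rho U^2a_x+c_pP\theta_x)-\chi\Theta\rho U^2\cY_xb_x .
\]
We have $w=0$ at the wall and $w_\zeta=-(J(a+r))_x$. Therefore
\[
\la w\,\pa_2p\ra=((J(a+r))_x,p)=\la p\,(a_x-\theta_x+p_x/P)\ra+O(\|W\|_\omega^2).
\]
So all the terms but the last add up to
$\frac12\la Q_x\ra+O(\|W\|_\omega^2)=\gamma\la Q\ra+O(\|W\|_\omega^2)$. By \eqref{adj} and
\eqref{prof}, the last one is bounded by
\[
\|b\|\,\|(J\chi\rho U^2\cY_x\Theta)_x\|\lesssim(Z+\|W\|_\omega)N .
\]

\step{Step 2. Viscous terms.}
Write $\int_{\rm w}f=\int_0^\ell f(x,0)e^{-2\gamma x}dx$. At the wall, $\varphi_1=a-\theta$,
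$\varphi_2=0$ and $G_1\cdot e_2=\pa_2U(2a+r)$. There we also have $\varphi_3=0$ for DT, and
$G_3\cdot e_2=0$ for NT. After integration by parts, the viscous terms equal
\begin{multline}\label{visc}
h^2\big\la\mu G_1\cdot\nabla\varphi_1+\mu G_2\cdot\nabla\varphi_2
+\lambda d\dv(\varphi_1,\varphi_2)+\kappa G_3\cdot\nabla\varphi_3\big\ra\\
+h^2\mu\int_{\rm w}\pa_2U\,(2a+r)(a-\theta)+O(\gamma h\|W\|N).
\end{multline}
We insert \eqref{G}. The part of the first integrand which is quadratic in
$(\nabla\xi,\nabla\theta)$ is
\begin{multline}\label{coer}
\mu U|\nabla\xi|^2+\lambda U(\dv\xi)^2+\frac{\kappa T|\nabla\theta|^2}{U+\delta}
+O\big(\chi U|\nabla\xi||\nabla\theta|+\chi U^3|\nabla\xi|^2\big)\\
\ge c\big(m|\nabla\xi|^2+|\nabla\theta|^2\big).
\end{multline}
The inequality holds for small $\delta$, because the constant in $O(\cdot)$ does not
depend on $\delta$ and $\chi U\le\delta\sqrt{U/(U+\delta)}$. Including the factor $h^2$, every
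other product is bounded by $C\omega|W|(hm|\nabla\xi|+h|\nabla\theta|+\omega|W|)$, with the
single exception of
\[
h^2\mu\,\pa_2U\big[(ae_2-\nabla\eta)\cdot\nabla a+b\,\pa_2b\big].
\]

\step{Step 3. The exceptional term.}
Since $a=-\pa_2\eta-r$, the bracket equals
\[
\tfrac12\pa_2\big(a^2+b^2+|\nabla\eta|^2\big)+\nabla\eta\cdot\nabla r .
\]
The last term contributes $O(\|W\|_\omega N)$, because $h\|\nabla r\|\lesssim N$. We integrate
the first term by parts, and $h^2\pa_2^2U\in\cO$ leaves $O(\|W\|_\omega^2)$ in the bulk. At
the wall, $b=0$ and $|\nabla\eta|^2=(a+r)^2$. Together with the wall term in
\eqref{visc}, we obtain
\begin{align*}
&h^2\mu\int_{\rm w}\pa_2U\Big[(2a+r)(a-\theta)-\frac{a^2}2-\frac{(a+r)^2}2\Big]\\
&\qquad=h\mu\int_{\rm w}\frac AJ\Big[(a-\theta)^2-\theta^2-r\theta-\frac{r^2}2\Big]
\ge-Ch\int_{\rm w}(\theta^2+r^2).
\end{align*}
The trace inequality on $\{z\le1\}$ reads
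$h\int_{\rm w}f^2\lesssim\|f\|_\omega(\|f\|_\omega+h\|\nabla f\|)$. Applied to $\theta$ and $r$, it
bounds the last expression below by $-C\|W\|_\omega N$.
\end{proof}

\subsection{Positivity of the energy flux}
For $K\ge1$ we write $f=f^<+f^>$, where $f^<$ contains the modes $|k|\le K$. These
projections are orthogonal for $(\cdot,\cdot)$. They commute with $\pa_x$, $\pa_\zeta$ and
multiplication by functions of $\zeta$.

\begin{lemma}\label{lemLo}
We have $\|p^<\|+\|w^<\|\le C_{\gamma,K}(h^{1/2}N+\|F\|)$. Consequently,
\begin{equation}\label{hW}
h\|W\|\le CK^{-1}N+C_{\gamma,K}(hN+\|F\|).
\end{equation}
\end{lemma}

\begin{proof}
Fix a mode $k$. For a function $f$ on $\R_+$, write $f\equiv0$ if
\[
\Big|\int f\phi\,d\zeta\Big|\le C_{\gamma,k}(h^{1/2}N+\|F\|)\|\phi\|_{H^1}
\qquad\text{for all }\phi\in H^1(\R_+).
\]
We have $\int\omega|\phi|^2\lesssim h\|\phi\|_{H^1}^2$. Therefore $(\cO W)_k\equiv0$, and
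$[\bar\phi e^{\tau x}]\le C_{\gamma,k}h^{1/2}\|\phi\|_{H^1}$.

Take $\varphi=m\bar\phi e^{\tau x}$ in \eqref{weak}. As $m-1$ and $mU-A_e$ belong to $\cO$, we
get $B_k\equiv0$ and $S_k\equiv0$. Then \eqref{eta} gives
$f_2:=\eta_k'-\alpha p_k\equiv0$. Next, take $\varphi=\bar\phi e^{\tau x}$ with $\phi(0)=0$.
Since $mUb=A_e\eta_x+\cO W$, the function $f_1:=p_k'+\tau^2A_e\eta_k$ satisfies the same
bound for such $\phi$.

Given $g_1,g_2\in L^2(\R_+)$, let $(\tilde p,\tilde\eta)$ solve \eqref{ode} with right-hand
side $(g_1,g_2)$. Integration by parts gives
\[
\int(g_1\eta_k-g_2p_k)=\int(f_1\tilde\eta-f_2\tilde p).
\]
By Lemma \ref{lemE} and duality,
$\|(p_k,\eta_k)\|_{L^2}\le C_{\gamma,k}(h^{1/2}N+\|F\|)$. We sum over the finitely many modes
$|k|\le K$. Finally, \eqref{hW} follows from \eqref{easy} and
$\|p^>\|\le K^{-1}\|p_x\|$.
\end{proof}

\begin{lemma}\label{lemQ}
There is $c>0$ with the following property. For all $\gamma\ge1$ and $\nu>0$, and all
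$h\le h_0(\gamma,\nu)$,
\[
\la Q\ra\ge cZ^2-\nu N^2-C_{\gamma,\nu}h^{-2}\|F\|^2,\qquad
h\|W\|\le\nu N+C_{\gamma,\nu}\|F\| .
\]
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{hW}. We prove the first in three steps.

\step{Step 1. Algebraic decomposition.}
From \eqref{Q},
\[
Q=\rho U^2b^2+p(a+r)+Q_1,\qquad Q_1:=aB+\theta S-\frac{\chi(B+S)^2}{c_pP}.
\]
For $z>0$ we substitute $a=(B-p)/(\rho U^2)$ and $\theta=(S+p)/(c_pP)$. This gives
\[
Q_1=Q_2-\frac{pB}{\rho U^2}+\frac{pS}{c_pP},\qquad
Q_2:=\frac{B^2}{\rho U^2}+\frac{S^2-\chi(B+S)^2}{c_pP}.
\]
We use $(B+S)^2\le(1+\frac{2\delta}U)B^2+(1+\frac U{2\delta})S^2$. For small $\delta$ we find
\begin{equation}\label{Q2}
Q_2\ge\Big(\frac1{\rho U^2}-\frac{2\delta}{c_pPU}\Big)B^2+\frac{US^2}{2c_pP(U+\delta)}
\ge cm^2(B^2+S^2).
\end{equation}
Let $0\le\sigma(z)\le1$ be smooth, equal to $0$ for $z\le z_0/2$ and to $1$ for $z\ge z_0$.
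We apply the decomposition to $\sigma Q_1$, and Lemma \ref{lemH} to $(1-\sigma)Q_1$. Then
\begin{equation}\label{split}
\la Q\ra\ge cZ^2-Cz_0^{1/2}N^2-(g_1B,p)+(g_2US,p)-(\eta_\zeta,p).
\end{equation}
Here $g_1=\sigma J/(\rho U^2)$ and $g_2=\sigma J/(c_pPU)$ lie in $\cB$, with bounds depending
on $z_0$. We denote by $\mathcal E$ any quantity satisfying
\[
|\mathcal E|\le C_{z_0,\gamma}K^{-1}N^2+C_{z_0,\gamma,K}\big(h^{1/2}N+h^{-1}\|F\|\big)N .
\]

\step{Step 2. Decoupling of $B$ and $S$ from $p$.}
By Lemma \ref{lemLo}, $(g_1B,p^<)=\mathcal E$. Write $p^>=\pa_x^*\Pi$. Then
$[\Pi]\le K^{-1}[p]\lesssim K^{-1}N$ and $\|\Pi\|\lesssim h^{-1}N$. The function $g_1\Pi$ vanishes
at the wall, so \eqref{weak} gives
\[
(g_1B,p^>)=(B_x,g_1\Pi)+(B\,\pa_xg_1,\Pi)=\mathcal E .
\]
The same argument, with $US$ in place of $B$, shows that $(g_2US,p)=\mathcal E$.

\step{Step 3. The virial identity.}
The coefficient $\alpha$ in \eqref{eta} does not depend on $x$. Hence
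$\|\eta_\zeta^<\|\lesssim\|p^<\|+N$. By Lemma \ref{lemLo},
\[
|(\eta_\zeta,p^<)|\lesssim\|p^<\|^2+N\|p^<\|\le\mathcal E+C_{\gamma,K}\|F\|^2 .
\]
For the high frequencies, $-(\eta_\zeta,p^>)=(p_\zeta,\eta^>)$. Since $\eta_x=w$, we have
$\|\eta^>\|\lesssim K^{-1}N$ and $[\eta^>]\lesssim h\|W\|+K^{-1}N$. So \eqref{weak} and \eqref{hW}
give
\[
(p_\zeta,\eta^>)=-((mUb)_x,\eta^>)+\mathcal E=(mUb,\,w^>-2\gamma\eta^>)+\mathcal E
=(mUb,b)+\mathcal E .
\]
In the last equality we used $w^>=b-\cY_xa-w^<$, Lemma \ref{lemLo}, and
$\|\cY_xa\|\lesssim h\|W\|$. The term $(mUb,b)$ is nonnegative.

We insert Steps 2 and 3 in \eqref{split}. We choose $z_0$ small, then $K$ large, and
finally $h$ small. Young's inequality then gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thmU}}\label{ss35}
Lemmas \ref{lemP} and \ref{lemR} give
\begin{equation}\label{ND}
N\lesssim D+Z+\|F\| .
\end{equation}
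With Lemma \ref{lemP} again, the term $C(\|W\|_\omega+Z)N$ in Lemma \ref{lemEn} is at most
$\frac c2D^2+C_1(Z^2+\|F\|^2)$, where $C_1$ is independent of $\gamma$. Hence Lemmas
\ref{lemEn} and \ref{lemQ} yield
\[
(c\gamma-C_1)Z^2+\tfrac c2D^2\le C\gamma\nu N^2+C_{\gamma,\nu}h^{-2}\|F\|^2 .
\]
We now fix $\gamma$ with $c\gamma\ge C_1+1$. Then we choose $\nu$ so small that, by \eqref{ND},
the term $C\gamma\nu N^2$ is absorbed. Finally we take $h_0$ small. \qed

\section{Existence for the Linearized System}\label{sec4}

From now on $\gamma$ is fixed and constants may depend on it. The letter $M\ge1$ denotes
an absolute exponent, which we enlarge finitely many times.

\begin{theorem}\label{thmL}
For an admissible profile, a suitable $\gamma$, and small $h$, the operator
$\cL:\bX\to L^2$ is an isomorphism. If $F,F_x\in L^2$, then $\Xi=\cL^{-1}F$ satisfies
\begin{equation}\label{inv}
\|\Xi\|_{\bX}+\|\Xi_x\|_{\bX}\le Ch^{-M}(\|F\|+\|F_x\|).
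\end{equation}
\end{theorem}

\begin{lemma}\label{lemX}
Under the conditions of Theorem \ref{thmU}, $\|\Xi\|_{\bX}\le Ch^{-M}\|\cL\Xi\|$.
\end{lemma}

\begin{proof}
We may assume that $\Xi$ is smooth. In this proof, ``$f\in H^j$'' means
$\|f\|_{H^j}\le Ch^{-M}\|F\|$. By Theorem \ref{thmU}, Lemma \ref{lemR}, \eqref{easy} and
\eqref{Gu}, we have $W\in L^2$, $\bu\in H^2$, and $\eta,r,\theta,p,G_1,G_2\in H^1$. Also
$\xi\in H^1$ on $\{z\ge1\}$.

Let $g:=G_1\cdot e_2-r\,\pa_2U=U\pa_2a+2a\,\pa_2U$. Then $g\in H^1$ and $(U^2a)_\zeta=JUg$. For
$z\le1$ we have $U=A\zeta/h$, and therefore
\[
A^2a=h\int_0^1t\,(JAg)(x,t\zeta)\,dt,\qquad Ab=h\int_0^1(Ub)_\zeta(x,t\zeta)\,dt .
\]
By Minkowski's inequality, the first formula gives $a\in H^1$. Hence
$\pa_2\eta=-a-r\in H^1$ and $\pa_2(Ub)=G_2\cdot e_2+\pa_2V\pa_2\eta\in H^1$. The second formula
now gives $b\in H^1$. It follows that $\eta\in H^2$ and $U\xi=\bu+\eta\,\pa_2\bU\in H^2$. So
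$ma,m\eta_x\in H^2$.

Finally, the third equation in \eqref{L} gives $\Delta(T\theta)\in L^2$. The function
$e^{-\gamma x}T\theta$ is $2\ell$-periodic and satisfies a homogeneous Dirichlet or Neumann
condition. The $H^2$ estimate for the Laplacian gives $\theta\in H^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
{\it Step 1. Deformation of the profile.}
For $0\le t\le1$, let
\[
(T^t,P^t,\cY^t)=(1-t)(T,P,\cY)+t\big(T_e(\infty),1,J_e(\infty)\zeta\big),\qquad
A^t=\frac{T^t}{P^t\cY^t_\zeta}.
\]
These profiles are admissible uniformly in $t$, and $\alpha(\infty)$ does not depend on
$t$. So Lemma \ref{lemX} holds for all $t$ with the same $\gamma,h_0,C$. The corresponding
operators depend continuously on $t$ in norm. By the method of continuity, it is
enough to prove that the operator at $t=1$ has dense range.

\step{Step 2. The problem at $t=1$.}
Now $A,T,J$ are constant, $P=1$, $V=0$, and $U$ depends only on $Y=J\zeta$. The Fourier
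modes decouple. For one mode, $b=\tau\eta$, $p=\theta-a-\eta'$ and $d=\tau U(a+\eta')$, where
$'=d/dY$. The homogeneous system is
\begin{align*}
Ua''+2U'a'-U'\eta''&=\cdots,\\
\big(1+h^2(\mu+\lambda)\tau U\big)\eta''+(1+h^2\lambda\tau U)a'&=\cdots,\\
\theta''&=\cdots .
\end{align*}
The dots are linear in $(a,\theta,\eta,\theta',\eta',Ua')$, with smooth coefficients. All
coefficients are analytic near $Y=0$ and constant for large $Y$. The coefficient of
$\eta''$ in the second equation never vanishes, as $\operatorname{Re}\tau>0$. So the
solutions on $(0,\infty)$ form a space of dimension six.

Near $Y=0$ the function $U$ is linear. For $\mathbf v=(a,\theta,\eta,\theta',\eta',a')$, the
system reads $Y\mathbf v'=\mathbf M(Y)\mathbf v$ with $\mathbf M$ analytic. Only the last
row of $\mathbf M(0)$ is nonzero, and its last entry is $-3$. So $\ker\mathbf M(0)$ has
dimension five, and no positive integer is an eigenvalue. Each vector of the kernel
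is therefore the initial value of a formal power series solution. Such a series
converges at a singular point of this kind \cite[Chapter 4]{CL}. Imposing the two
conditions \eqref{wall}, we obtain a space $\mathcal V_0$ of solutions which are smooth
at $Y=0$, with $\dim\mathcal V_0\ge3$.

The system with constant coefficients for large $Y$ has no purely imaginary
exponent. Otherwise, cutting off such a solution smoothly to $R<Y<2R$ would give
$\|\Xi\|_{\bX}\ge c_hR^{1/2}$ and $\|\cL\Xi\|\le C_hR^{-1/2}$, contrary to Lemma \ref{lemX}.
That system is invariant under $(a,\theta,\eta)(Y)\mapsto(a,\theta,-\eta)(-Y)$. Hence the
space $\mathcal V_\infty$ of exponentially decaying solutions has dimension three.

By Lemma \ref{lemX}, $\mathcal V_0\cap\mathcal V_\infty=\{0\}$. So every homogeneous solution
lies in $\mathcal V_0\oplus\mathcal V_\infty$. Given $F_k\in C_c^\infty((0,\infty))$, take the
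solution of the inhomogeneous system which vanishes near $Y=0$. For large $Y$ it
equals $\mathbf v_0+\mathbf v_\infty$ with $\mathbf v_0\in\mathcal V_0$ and
$\mathbf v_\infty\in\mathcal V_\infty$. Subtracting $\mathbf v_0$, we obtain a preimage of
$F_ke^{\tau x}$ in $\bX$. Thus the range is dense.

\step{Step 3. One more derivative.}
Return to the given profile. Translations in $x$ preserve $\bX$, and the commutator
$[\pa_x,\cL]$ has norm at most $Ch^{-M}$ from $\bX$ to $L^2$. We apply Lemma \ref{lemX} to
the difference quotients of $\Xi$ in $x$. This gives $\Xi_x\in\bX$ and \eqref{inv}, with a
larger $M$.
\end{proof}

\section{Construction of the Approximate Solution}\label{sec5}

The construction in \cite{GW2} assumes subsonic flow and small $L$, so we give one that
covers our setting.

\begin{theorem}\label{thmA}
Under the hypotheses of Theorem \ref{main}, for every $n\ge2$ there is an admissible
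profile $(A,T,\cY)$ such that
\begin{equation}\label{small}
\|(\cR,\cR_x)\|_{L^2((0,L)\times\R_+)}\le C_nh^n .
\end{equation}
In the case DT it satisfies $T(x,0)=T_b(x)$ on $[0,L]$. It has the form \eqref{ansatz},
up to terms of order $h^{n+1}$.
\end{theorem}

\subsection{The leading terms}
Let $\cY_e(\zeta)$ be the inverse of $Y\mapsto\int_0^Y\rho_Eu_E$, and let
$(A_e,T_e)=(u_E,T_E)\circ\cY_e$. This is an outer state, and $\cY_e'=J_e$. For the layer,
define $\bar\cY(x,z)$ by
\[
\int_0^{\bar\cY}\bar\rho_p\bar u_p\,dy=\int_0^zm(z')\,dz' .
\]
By \eqref{H2}, the square root of twice the left-hand side is smooth in the upper limit
and has positive derivative at $0$. Hence $\bar\cY$ is smooth up to $z=0$, and
$\bar J:=\bar\cY_z>0$. Let $\bar U=m\bar A$ and $\bar T$ be the values of $\bar u_p$ and
$\bar T_p$ at $y=\bar\cY$. There $\bar v_p=\bar U\bar\cY_x$, and \eqref{Pr} becomes
\begin{equation}\label{vM}
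m\bar U_x=\mu\Big(\frac{\bar U_z}{\bar J}\Big)_z,\qquad
c_pm\bar T_x=\kappa\Big(\frac{\bar T_z}{\bar J}\Big)_z+\mu\frac{\bar U_z^2}{\bar J},\qquad
\bar A\bar J=\bar T .
\end{equation}
The functions $\bar A,\bar T$ are positive. The differences $A_p^0:=\bar A-A_e(0)$ and
$T_p^0:=\bar T-T_e(0)$ are rapidly decreasing.

We extend functions from $[0,L]$ to smooth $\ell$-periodic functions by a linear operator
acting on $x$ alone, namely Seeley's extension followed by a cut-off. We apply it to
$\log(\bar A/A_e(0))$ and $\log(\bar T/T_e(0))$. This preserves positivity, decay and the
condition NT. For all $x$ we then set
\[
\bar J=\bar T/\bar A,\qquad \cY_p^0=-\int_z^\infty(\bar J-J_e(0))\,dz' .
\]

\subsection{The corrector problems}

\begin{lemma}\label{lemC1}
Let $f_1,\dots,f_4$ be rapidly decreasing on $[0,L]\times[0,\infty)$, and let $g$ be smooth.
Then there is a rapidly decreasing solution, with $\eta(x,0)=g(x)$, of
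\[
\frac{A_e^2}{T_e}a_x+p_x=f_1,\quad A_e\eta_{xx}+p_\zeta=f_2,\quad c_p\theta_x-p_x=f_3,\quad
\eta_\zeta+J_e(a+p-\theta)=f_4 .
\]
\end{lemma}

\begin{proof}
After subtracting a lifting we may assume $g=0$. Extend the data to smooth Floquet
functions. For each mode, eliminating $a$ and $\theta$ leads to \eqref{ode}. The Fourier
coefficients of the data decay faster than any power of $k$. By Lemma \ref{lemE}, the
series converges to a rapidly decreasing solution.
\end{proof}

The linearization of \eqref{vM} for perturbations $(\su,\st)$ of $(\bar U,\bar T)$ is
\begin{equation}\label{LP}
\begin{split}
m\su_x-\mu\big(\bar J^{-1}(\su_z+\bar U_zq)\big)_z&=f_1,\qquad
q:=\su/\bar U-\st/\bar T,\\
c_pm\st_x-\kappa\big(\bar J^{-1}(\st_z+\bar T_zq)\big)_z
-\mu\bar J^{-1}(2\bar U_z\su_z+\bar U_z^2q)&=f_2 .
\end{split}
\end{equation}

\begin{lemma}\label{lemC2}
Let $f_1,f_2$ be rapidly decreasing on $[0,L]\times[0,\infty)$, and let $g$ be smooth. Then
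\eqref{LP} has a rapidly decreasing solution such that, at $z=0$, we have $\su=0$ and
$\st_z=g$ (NT) or $\st=g$ (DT).
\end{lemma}

\begin{proof}
Again we may assume $g=0$. Extend $f_1,f_2$ smoothly to $x\le L$, so that they vanish for
$x\le-\frac12$. In this proof, norms are taken in $z\in\R_+$.

\step{Step 1. Weak solution.}
Let $\mathcal V=H_0^1\times H^1$ for NT, and $\mathcal V=H_0^1\times H_0^1$ for DT. Hardy's
inequality gives $\|q\|\lesssim\|\su\|_{H^1}+\|\st\|$. So the terms of \eqref{LP} without $\pa_x$
define a bounded bilinear form on $\mathcal V$, which depends smoothly on $x$.

Near $z=0$, the function $\beta=\bar U_z/(\bar J\bar U)$ equals $1/(\bar J(x,0)z)$ plus a smooth
function. Hence $\beta_z\le C$, and
\[
\int\beta\,\su\su_z=-\frac12\int\beta_z\su^2\ge-C\|\su\|^2 .
\]
The form of the first equation, tested with $\su$, is therefore at least
$c\|\su_z\|^2-C\|(\su,\st)\|^2$. That of the second, tested with $\st$, is at least
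$c\|\st_z\|^2-C\|\su\|_{H^1}^2-C\|\st\|^2$. We multiply the first equation by a large
constant and use $\|f\|^2\le\nu\|f_z\|^2+C_\nu\|\sqrt mf\|^2$. The total form is then at least
\[
c\|(\su,\st)\|_{H^1}^2-C\|\sqrt m(\su,\st)\|^2 .
\]
By Lions' theorem \cite[Chapter 3]{LM}, a parabolic problem whose form is bounded and
satisfies such an inequality has a unique solution in $L^2_x\mathcal V$, for each source
in $L^2_x\mathcal V'$ and zero initial value. We apply it on $(-1,L)$ with the pivot space
$L^2(m\,dz)$.

The solution vanishes for $x\le-\frac12$. So backward difference quotients show that it is
smooth in $x$ with values in $\mathcal V$. The weights $\min(1+z,R)^j$ have logarithmic
derivatives bounded uniformly in $R$, so the same estimates hold with these weights.
Letting $R\to\infty$ gives decay of every order.

\step{Step 2. Regularity in $z$.}
For $z\ge1$, the equations express the higher $z$-derivatives in terms of lower ones. On
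$(0,1)$, suppose that $\su,\st\in C^\infty_xH^j_z$ for some $j\ge1$. The first equation shows
that $g_1:=\su_z+\bar U_z\su/\bar U$ belongs to $C_x^\infty H^j_z$. Since
$(\bar U\su)_z=\bar Ug_1$, we have
\[
\frac\su z=\frac1{\bar A}\int_0^1t\,(\bar Ag_1)(x,tz)\,dt\in C_x^\infty H^j_z .
\]
Thus $q,\su_z\in C_x^\infty H_z^j$. The second equation then gives
$\st_z\in C_x^\infty H^j_z$. By induction the solution is smooth. For NT, the natural
boundary condition $\st_z+\bar T_zq=0$ reduces to $\st_z=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\leavevmode

\step{Step 1. Two-scale expansions.}
Let $\cT$ be the class of families with an expansion
\[
f\sim\sum_{j\ge0}h^j\big(f_e^j(x,\zeta)+f_p^j(x,z)\big).
\]
We require the \emph{outer terms} $f_e^j$ and the \emph{layer terms} $f_p^j$ to be rapidly
decreasing, except for an additive constant in $f_e^0$. We also require the remainder
after order $j$, and its derivatives in $\pa_x$ and $h\pa_\zeta$, to be
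$O(h^{j+1}(1+\zeta)^{-i})$ for every $i$. In this subsection, $f=O(h^j)$ means that the
terms of order less than $j$ vanish.

The class $\cT$ is stable under $\pa_x$, $h\pa_\zeta$ and smooth functions $\Psi$. Indeed,
$\Psi(f_e+f_p)-\Psi(f_e)$ decreases rapidly in $z$, and in it we may expand $f_e(x,hz)$ by
Taylor's formula. Also $m\in\cT$, and $f-f_e^0\in\cO$ for every $f\in\cT$.

For the moment we treat $P$ in \eqref{res} as an independent unknown. We keep
$\rho=1/(AJ)$ and add the residual $\cR_4=PAJ-T$. We look for
\begin{equation}\label{ansatz}
\begin{split}
(A,T,P)&=(A_e+A_p^0,\,T_e+T_p^0,\,1)
+\sum_{j=1}^nh^j(A_e^j+A_p^j,\,T_e^j+T_p^j,\,P_e^j+P_p^j),\\
\cY&=\cY_e+h\cY_p^0+\sum_{j=1}^nh^j(\cY_e^j+h\cY_p^j).
\end{split}
\end{equation}
With $T_e^0=T_e$, the conditions at the wall are
\begin{equation}\label{match}
\cY_e^j=-\cY_p^{j-1},\qquad \pa_zT_p^j=-\pa_\zeta T_e^{j-1}\ \text{(NT)}\quad\text{or}\quad
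T_p^j=-T_e^j\ \text{(DT)}.
\end{equation}
Each term is constructed on $[0,L]$ and then extended periodically. Subtracting a cut-off
lifting supported outside $[0,L]$, we arrange that \eqref{match} holds for all $x$.

The residuals are smooth functions of $h$, of $m,A,T,J,\cY_x,P,P_\zeta$, and of the
derivatives of these in $\pa_x$ and $h\pa_\zeta$. All these arguments lie in $\cT$. Moreover
$\cY_x=O(h)$ and $P-1=O(h)$. Consequently, at order zero and for fixed $z$, the residuals
$J\cR_1$, $J\cR_3$ and $\cR_4$ reduce to the three equations \eqref{vM}.

\step{Step 2. Induction.}
We claim that the terms of index less than $j$ can be chosen so that, on $[0,L]$,
\begin{equation}\label{ind}
\cR_1,\cR_3,\cR_4=O(h^j),\qquad \cR_2=h^{j-1}g_j(x,z)+O(h^j),
\end{equation}
with a layer term $g_j$. For $j=1$ this holds with $g_1=0$, by \eqref{vM} and because
$V=O(h)$ and $\dv\bU\in\cT$. Assume \eqref{ind}. We add the terms of index $j$ in three
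stages.

(a) Let $P_p^j=\int_z^\infty\bar Jg_j\,dz'$. This cancels $g_j$. Since $\cY_x=O(h)$, it changes
the other residuals by $O(h^j)$. All four residuals are now $O(h^j)$.

(b) Add the outer terms $(A_e^j,T_e^j,P_e^j,\cY_e^j)=(A_ea,T_e\theta,p,\eta)$. They change the
arguments of the residuals by $O(h^j)$. Up to positive factors depending on $\zeta$, the
outer terms of order $j$ in the residuals change by the four expressions in Lemma
\ref{lemC1}. We use that lemma to cancel them, with the first condition in \eqref{match}.

(c) Add $A_p^j=\su/m$, $T_p^j=\st$ and $\cY_p^j=-\int_z^\infty\dot J\,dz'$. These do not change
the outer terms of the residuals, and they change $\cR_2$ by $O(h^j)$. The layer term of
order $j$ in $\cR_4$ vanishes if $\dot J=-\bar Jq+g$, where $g$ is a known rapidly decreasing
function. With this choice, the layer terms of order $j$ in $J\cR_1$ and $J\cR_3$ vanish if
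$(\su,\st)$ solves \eqref{LP} with known sources. We apply Lemma \ref{lemC2} with the second
condition in \eqref{match}. The function $\su/m$ is smooth because $\su(x,0)=0$.

This proves \eqref{ind} with $j+1$ in place of $j$.

\step{Step 3. Conclusion.}
Let $\sigma\in C_c^\infty([0,\infty))$ equal $1$ near $0$. After $n$ steps, we add
$-h^{n+1}\cY_p^n(x,0)\sigma(\zeta)$ to $\cY$. For NT we also add
$-h^{n+1}z\sigma(z)\pa_\zeta T_e^n(x,0)$ to $T$. The wall conditions now hold exactly, and the
residuals have changed by $O(h^{n+1})$. Finally we replace $P$ by $T/(AJ)$. On $[0,L]$ this
changes $P$ by $O(h^{n+1})$, and so changes $\cR$ by $O(h^n)$. This gives \eqref{small}.

For small $h$, the functions $A,T,J$ are close to $\bar A,\bar T,\bar J$ for bounded $z$, and
close to $A_e,T_e,J_e$ for large $z$. So they are bounded below by a positive constant.
Since $A_eJ_e=T_e$ and $\bar A\bar J=\bar T$ for all $x$, we have $P-1=O(h)$ in $\cT$ for all
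$x$. Hence $P_\zeta\in\cO$. The other conditions in Definition \ref{adm} follow from Step 1.
\qed

\section{Proof of Main Theorem}\label{sec6}

For an open set $I\subset(0,L)$, let $\|\Xi\|_I$ denote $\|\Xi\|_{\bX}+\|\Xi_x\|_{\bX}$ with all
integrals restricted to $I\times\R_+$. No Floquet condition is involved in this norm. We
also write $|F|_1:=\|(F,F_x)\|_{L^2((0,L)\times\R_+)}$. For the profile of Theorem
\ref{thmA}, set
\[
\cR[\Xi]:=\cR\big(A(1+a),T(1+\theta),\cY+\eta\big).
\]

\begin{theorem}\label{thmN}
There is an absolute constant $M$ such that the following holds for $n\ge5M$ and small $h$.
\begin{enumerate}
\item The equation $\cR[\Xi]=0$ has a solution on $(0,L)\times\R_+$ satisfying \eqref{wall}
and $\|\Xi\|_{(0,L)}\le C_nh^{n-M}$.
\item Let $I=(0,l)\cup(L-l,L)$ with $0<l<L/2$, and let $h\le h_0(n,l)$. If $\Xi'$ is any solution
satisfying \eqref{wall} and $\|\Xi'\|_{(0,L)}\le h^{3M}$, then
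\[
\|\Xi-\Xi'\|_{(0,L)}\le C_{n,l}\,h^{-2M}\|\Xi-\Xi'\|_I .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
{\it Step 1. The nonlinear terms.}
Let $\pa=(\pa_x,\pa_\zeta)$ and
\[
\mathbf j=(a,\ \theta,\ \pa\eta,\ m\,\pa a,\ \pa\theta,\ m\,\pa\eta_x).
\]
The $H^1$ norms of $\mathbf j$ and $\mathbf j_x$ on $(0,L)\times\R_+$ are at most
$Ch^{-2}\|\Xi\|_{(0,L)}$. The perturbed velocity is $mA(1+a)(1,\cY_x+\eta_x)$. So the perturbed
fields \eqref{fields}, and the physical gradients of the perturbed velocity and
temperature, are smooth functions of $(x,\zeta,\mathbf j)$ for $|\mathbf j|\le c$. Therefore
\[
\cR[\Xi]=\Psi_0(x,\zeta,\mathbf j)+\Psi_1(x,\zeta,\mathbf j)\,\pa\mathbf j .
\]
The derivatives of $\Psi_0,\Psi_1$ up to order four are bounded by a fixed power of
$h^{-1}$.

The space $H^1_xH^1_\zeta$ embeds in $L^\infty$, is an algebra, and acts by multiplication on
$H^1_xL^2_\zeta$. Let $\mathcal N[\Xi]:=\cR[\Xi]-\cR[0]-\cL\Xi$. After enlarging $M$, Taylor's
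formula gives
\begin{equation}\label{quad}
|\mathcal N[\Xi]-\mathcal N[\Xi']|_1\le Ch^{-M}\big(\|\Xi\|_{(0,L)}+\|\Xi'\|_{(0,L)}\big)
\|\Xi-\Xi'\|_{(0,L)}
\end{equation}
whenever both norms are at most $h^M$. We may also assume that $M\geq 2$ and
$|\cL\Xi|_1\le Ch^{-M}\|\Xi\|_{(0,L)}$, with the same bound on subintervals.

\step{Step 2. Existence.}
Let $\mathbf E$ extend functions from $(0,L)$ to Floquet functions, by reflection at the end
points followed by a cut-off in $(-1,L+1)$. Then
$\|\mathbf EF\|+\|(\mathbf EF)_x\|\le C|F|_1$. Consider the map
\[
\Xi\longmapsto-\cL^{-1}\mathbf E\big(\cR[0]+\mathcal N[\Xi]\big).
\]
By \eqref{inv}, \eqref{small} and \eqref{quad}, it preserves the ball
$\|\Xi\|_{\bX}+\|\Xi_x\|_{\bX}\le C_nh^{n-M}$ for a suitable $C_n$. Its Lipschitz constant there
is $O(h^{n-3M})$. Its fixed point satisfies $\cR[\Xi]=0$ for $0<x<L$.

\step{Step 3. Stability.}
Let $\sigma\in C_c^\infty((0,L))$ equal $1$ outside $I$. We extend $\sigma(\Xi-\Xi')$ by zero to one
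period, and then to a Floquet function. On that period,
\[
\cL\big(\sigma(\Xi-\Xi')\big)=[\cL,\sigma](\Xi-\Xi')
-\sigma\big(\mathcal N[\Xi]-\mathcal N[\Xi']\big).
\]
The commutator vanishes outside $I$. So \eqref{inv} and \eqref{quad} give
\[
\|\Xi-\Xi'\|_{(0,L)}\le Ch^{-2M}\|\Xi-\Xi'\|_I+Ch^M\|\Xi-\Xi'\|_{(0,L)} .
\]
The last term is absorbed for small $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n=5M$, and denote the solution of Theorem \ref{thmN} by
$(A^\eps,T^\eps,\cY^\eps)=(A(1+a),T(1+\theta),\cY+\eta)$. The functions $\mathbf j$ and $\eta$ are
continuous and are $O(h^2)$ in $L^\infty$. So $(x,\zeta)\mapsto(x,\cY^\eps)$ is a bi-Lipschitz
$C^1$ diffeomorphism of $\overline\Omega$. Such a map preserves $C\cap H^1_{loc}$. By Step 1
above, the density and the gradients of the velocity and the temperature belong to this
class. Hence \eqref{fields} defines a strong solution of \eqref{NSF}--\eqref{BC} with the
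stated regularity.

Let $Y=\cY^\eps(x,\zeta)$. We have $\bar\cY=J_e(0)z+\cY_p^0(x,z)+\cY_e^1(x,0)$, and so
\eqref{ansatz} gives
\[
|Y-\cY_e(\zeta)|\le Ch,\qquad |Y/h-\bar\cY(x,z)|\le Ch(1+z)^2,\qquad Y/h,\ \bar\cY\ge cz .
\]
Thus, with an error $O(h)$, outer terms may be evaluated at $\cY_e(\zeta)$ instead of $Y$, and
layer terms at $\bar\cY$ instead of $Y/h$. By \eqref{fields} and the rules for $\cT$, uniformly
in $\Omega$,
\begin{align*}
(\rho^\eps,U^\eps,T^\eps)&=(T_e^{-1},A_e,T_e)(\zeta)+(\bar T^{-1},\bar U,\bar T)(x,z)
-(T_e^{-1},A_e,T_e)(0)+O(h),\\
h^{-1}V^\eps&=A_e\pa_x\cY_e^1(x,\zeta)+\bar U\bar\cY_x-A_e(0)\pa_x\cY_e^1(x,0)+O(h).
\end{align*}
Here $\bar U\bar\cY_x=\bar v_p$, and its limit as $z\to\infty$ is $A_e(0)\pa_x\cY_e^1(x,0)$. This
is \eqref{exp}, with $v_E^1(x,\cY_e(\zeta)):=A_e\pa_x\cY_e^1(x,\zeta)$. Finally, at the wall,
\[
h\pa_Y(U^\eps,T^\eps)=\frac{(A^\eps,\,hT^\eps_\zeta)}{\cY^\eps_\zeta}
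=\frac{(\bar U_z,\bar T_z)}{\bar J}+O(h)=\pa_y(\bar u_p,\bar T_p)+O(h),
\]
which is \eqref{flux}.
\end{proof}

\appendix
\section{Existence of Self-Similar Layers}\label{app}

Self-similar compressible layers are classical. We include an existence proof to show that
Theorem \ref{main} applies at every Mach number and on every interval.

\begin{proposition}
Let $u_*=u_E(0)$ and $T_*=T_E(0)$ be any positive numbers. For NT, and for DT with any
constant $T_b>0$, there is a solution of \eqref{Pr} which is an attached layer on $[0,L]$ for
every $L$.
\end{proposition}

\begin{proof}
Let $s=y/\sqrt{1+x}$. We look for $(\bar u_p,\bar T_p)=(\su,\st)(s)$ with the stream function
$\sqrt{1+x}\,f(s)$. Then \eqref{Pr} becomes
\[
f'=\su/\st,\quad f(0)=0,\qquad \mu\su''+\tfrac12f\su'=0,\qquad
\kappa\st''+\tfrac{c_p}2f\st'+\mu(\su')^2=0 .
\]
For NT put $T_b=T_*$. Let $T_-=\min(T_b,T_*)$, $\sigma=c_p\mu/\kappa$ and
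$\sigma_0=\min(1,\sigma)$. For a small $c_1>0$, consider the closed convex set
\[
\mathcal K=\{g\in C([0,\infty)):\ c_1\min(s,1)\le g\le u_*/T_-\}
\]
with the topology of locally uniform convergence. Given $g\in\mathcal K$, put $f=\int_0^sg$ and
$\phi=\frac1{2\mu}\int_0^sf$. The function $\phi$ is convex and increasing. The two second order
equations, with their boundary conditions, are solved by
\[
\su=\beta\int_0^se^{-\phi},\qquad \beta=\frac{u_*}{\int_0^\infty e^{-\phi}},\qquad
\st=T_*+\st_0+\beta_1\frac{\int_s^\infty e^{-\sigma\phi}}{\int_0^\infty e^{-\sigma\phi}},
\]
where
\[
\st_0(s)=\frac{\mu\beta^2}\kappa\int_s^\infty\!\!\int_0^t
e^{-\sigma\phi(t)+(\sigma-2)\phi(t')}\,dt'dt .
\]
Here $\beta_1=0$ for NT, and $\beta_1=T_b-T_*-\st_0(0)$ for DT.

For $t'\le t$, the exponent is at most $-\sigma_0(\phi(t)+\phi(t'))$. By convexity,
$\sigma_0\phi(t)\ge\phi(\sigma_0t)$. Hence $0\le\st_0\le\mu u_*^2/(2\kappa\sigma_0^2)$. Also
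$e^{\sigma\phi}\st'$ is decreasing, so $\st\ge T_-$. Thus $T_-\le\st\le T_+$, with $T_+$
independent of $g$ and $c_1$.

Next, $\int_0^\infty e^{-\phi}\le Cc_1^{-1/2}$, and $\phi\le C$ on $[0,1]$. It follows that
\[
c\,c_1^{1/2}\min(s,1)\le\su/\st\le u_*/T_-,
\]
with $c$ independent of $c_1$. For small $c_1$, the map $g\mapsto\su/\st$ therefore preserves
$\mathcal K$. It is continuous by dominated convergence, and its image is locally
equi-Lipschitz. The Schauder--Tychonoff theorem gives a fixed point. For this solution,
$\su'$ and $\st'$ have Gaussian decay. The equations give smoothness and the decay of all
higher derivatives. Since $\su'>0$, the conditions \eqref{H2} hold.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary Differential
Equations}, McGraw-Hill, 1955.

\bibitem{GZ} C. Gao and L. Zhang, On the steady Prandtl boundary layer expansions,
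arXiv:2001.10700.

\bibitem{GM} D. G\'erard-Varet and Y. Maekawa, Sobolev stability of Prandtl expansions
for the steady Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 233 (2019);
arXiv:1805.02928.

\bibitem{GI} Y. Guo and S. Iyer, Validity of steady Prandtl layer expansions,
\emph{Comm. Pure Appl. Math.} 76 (2023); arXiv:1805.05891.

\bibitem{GLMZ} Y. Guo, H. Li, X. Ma and M. Zhang, Validity of three-dimensional
axisymmetric steady Prandtl expansion, arXiv:2611.02492.

\bibitem{GN} Y. Guo and T. Nguyen, Prandtl boundary layer expansions of steady
Navier--Stokes flows over a moving plate, \emph{Ann. PDE} 3 (2017); arXiv:1411.6984.

\bibitem{GW} Y. Guo and Y. Wang, Validity of Prandtl expansion for steady compressible
Navier--Stokes--Fourier flows, arXiv:2501.13360.

\bibitem{GW2} Y. Guo and Y. Wang, Steady Prandtl layer for compressible fluids,
arXiv:2509.13988.

\bibitem{IM} S. Iyer and N. Masmoudi, Global-in-$x$ stability of steady Prandtl
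expansions for 2D Navier--Stokes flows, arXiv:2008.12347.

\bibitem{LYZ} S. Li, T. Yang and Z. Zhang, Structural stability of boundary layers in
the entire subsonic regime, arXiv:2501.16268.

\bibitem{Lig} M. J. Lighthill, On boundary layers and upstream influence. II.
Supersonic flows without separation, \emph{Proc. Roy. Soc. London A} 217 (1953),
478--507.

\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-Homogeneous Boundary Value Problems
and Applications}, Vol. I, Springer, 1972.

\bibitem{MN} A. Matsumura and T. Nishida, Initial boundary value problems for the
equations of motion of compressible viscous and heat-conductive fluids,
\emph{Comm. Math. Phys.} 89 (1983), 445--464.

\bibitem{MW} A. L. Mazzucato, D. Wang, W. Wang, Y. Wang and W. Wei, Validity of steady
Prandtl-type expansion in the half-plane with strong suction, arXiv:2611.38309.

\bibitem{NNH} J. Nordstr\"om, N. Nordin and D. Henningson, The fringe region technique
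and the Fourier method used in the direct numerical simulation of spatially evolving
viscous flows, \emph{SIAM J. Sci. Comput.} 20 (1999), 1365--1393.

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary
Layer Theory}, Chapman \& Hall/CRC, 1999.

\end{thebibliography}
\end{document}
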